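# Diffusivity and volume doubling under non-negative Ollivier curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary lazy random walk on a finite graph with degrees at most Δ and non-negative Ollivier–Ricci curvature satisfies E d(X₀,X_t)² ≤ CΔ²t. This settles the stationary diffusivity conjecture of Brena, Hutchcroft and Münch. We also prove a Bishop–Gromov inequality: at every scale, volume doubling holds around most vertices. Both results extend to reversible chains. In that generality exceptional vertices exist. We construct a non-negatively curved graph of bounded degree, with conductances bounded above and below, on which volume doubling, diffusivity and the elliptic Harnack inequality all fail.

## 1. Introduction

### Setting

Let G=(V,E) be a connected graph with graph distance d. Let P be a Markov kernel on V, reversible with respect to a positive measure π. We assume that, for some p∈(0,1/2],

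- P(x,x) ≥ 1/2 for all x;
- P(x,y) ≥ p if x∼y, and P(x,y)=0 if d(x,y)≥2.

The main example is the lazy simple random walk on a graph with degrees at most Δ, where π=deg and p=1/(2Δ).

The chain has *non-negative Ollivier curvature* if, for every edge xy, the laws P(x,·) and P(y,·) have a coupling (X,Y) with E d(X,Y)≤1. It has *non-negative sectional curvature* if one can even take d(X,Y)≤1 almost surely. We write

$$D_t(x)=\mathbf E_x\,d(x,X_t),\qquad \operatorname{vol}(x,r)=\pi(B(x,r)),\qquad A^{+r}=\{x:d(x,A)\le r\}.$$

The letters c and C denote positive universal constants.

### Previous results

On a manifold with non-negative Ricci curvature, volume is doubling by the Bishop–Gromov theorem, and Brownian motion is at most diffusive. Ollivier [10, Problem L] asked for a discrete Bishop–Gromov theorem. The following is known for non-negatively curved graphs of bounded degree.

- Salez [11] proved that the stationary walk has displacement o(t). Brena, Hutchcroft and Münch [2, §1] conjectured that this can be improved to O(√t). They also conjectured the same bound from every starting vertex.
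- For finite graphs they proved that the average over x of E_x d(x,X_t)² is O(t(log t)^{3/2}). For transitive graphs they proved polynomial growth, and diffusivity with a non-explicit constant. Zhou [12] proved the pointwise bound t^{1+o(1)}.
- Polynomial growth without transitivity is announced in the recent preprints [13, 14]. With the Carne–Varopoulos inequality it gives E_x d(x,X_t)²=O(t log t). This is the best general bound I know of.

I have not had access to the full texts of [13, 14] or of the related preprint [15], and nothing from them is used. Theorem 3 shows that, for reversible chains, polynomial growth and non-negative curvature together imply neither pointwise diffusivity nor pointwise doubling.

### New results

**Theorem 1.** Suppose P has non-negative Ollivier curvature, and let Λ⊂V be finite.

(a) For every integer t≥0 and every K≥10⁵/p,

$$\pi\{x\in\Lambda: D_t(x)>K\sqrt t\}\le 2\exp(-10^{-5}\sqrt p\,K^2)\,\pi(\Lambda^{+K\sqrt t}).$$

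(b) For every integer r≥1 and every u≥Cp⁻³,

$$\pi\{x\in\Lambda:\operatorname{vol}(x,2r)>e^u\operatorname{vol}(x,r)\}\le 2\exp(-cp^{3/2}u)\,\pi(\Lambda^{+r}).$$

**Corollary 2.** Suppose in addition that V is finite and π(V)=1. Then for all integers t,r≥1,

$$\mathbf E_\pi\, d(X_0,X_t)^2\le \frac{Ct}{p^2},\qquad \sum_x\pi(x)\log\frac{\operatorname{vol}(x,2r)}{\operatorname{vol}(x,r)}\le \frac C{p^3}.$$

Moreover, if |V|≥2, the conductance Φ and the mean distance ℓ=Σπ(x)π(y)d(x,y) satisfy Φ ≤ Cp^{-3/2}/ℓ.

The first inequality is the conjectured O(√t) form of Salez's theorem. Cycles show that the orders t and 1/ℓ are optimal. For the lazy simple random walk on a non-negatively curved transitive graph, finite or infinite, we obtain at every vertex

$$\mathbf E_x\,d(x,X_t)^2\le C\Delta^2t,\qquad |B(x,2r)|\le e^{C\Delta^3}|B(x,r)|.\tag{1}$$

**Theorem 3.** There is an infinite connected simple graph, with degrees at most 17 and conductances in [c,1], whose lazy random walk has non-negative sectional curvature. Its balls satisfy |B(z,r)|≤2(2r+1)². Nevertheless, for some vertex o:

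1. vol(o,2r) ≥ r^{1/30} vol(o,r) for infinitely many integers r;
2. D_t(o) ≥ c√(t log t) for infinitely many t;
3. the elliptic Harnack inequality fails: the ratio max f/min f over B(z,r) is unbounded among all z, r and all f that are positive and harmonic on B(z,2r).

So the doubling form of Bishop–Gromov holds at typical points but fails pointwise, even for uniformly elliptic reversible chains whose measure is comparable to counting measure. The rate in item 2 matches the Carne–Varopoulos upper bound.

The pointwise conjecture for graphs with all conductances *exactly* equal is not decided here. Section 6 shows that it fails for multigraphs if the conductances may lie in [1−ε,1].

### Method

In Lemma 4 we concatenate optimal transport plans along a geodesic, as do Cushing, Kamtue, Koolen, Liu, Münch and Peyerimhoff [4, §7]. This device is related to path coupling [3]. In [4] it is used in the equality case of the Bonnet–Myers theorem, where it forces mass to travel along geodesics.

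We perturb the concatenated plan by one extra step along the geodesic. This gives the couplings behind Theorem 1. The equality case suggests one feature of the counterexample. There the distance from o has constant Laplacian on long stretches, so optimal plans must carry radial geodesics to radial geodesics. We build such plans directly.

The main new step in Theorem 1 is Lemma 7. It says that the set of vertices where the displacement grows superdiffusively between two comparable times must expand exponentially.

## 2. Transport along geodesics

In Sections 2–4, P has non-negative Ollivier curvature. The two lemmas of this section are known [2, 9, 11]. We include proofs for completeness.

**Lemma 4.** For x≠y there is a coupling (X,Y) of P(x,·) and P(y,·) with E d(X,Y)≤d(x,y) and **P**(d(X,Y)<d(x,y))≥p.

*Proof.* Let x=x₀,…,x_n=y be a geodesic. Gluing optimal plans for its n edges gives a coupling of cost at most n. Among all couplings of cost at most n, choose γ maximizing γ(x₁,y).

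Suppose γ(x₁,b)>0 for some b with d(x₁,b)≥n. Then b≠y, so γ(x₁,y)<P(x,x₁)≤1/2≤P(y,y). Hence γ(a,y)>0 for some a≠x₁. Move a small mass from each of (x₁,b) and (a,y) to (x₁,y) and (a,b). The marginals are unchanged. The cost does not increase, since

$$d(x_1,y)+d(a,b)\le (n-1)+d(a,y)+1\le d(x_1,b)+d(a,y).$$

This contradicts maximality. So the distance decreases whenever X=x₁, which has probability at least p. ∎

**Lemma 5.** Let t≥0.

(i) The function D_t is 2-Lipschitz.

(ii) Under **P**_x, the variable d(x,X_t) has variance at most t. For t≥1 and a>0, we have **P**_x(d(x,X_t)≤D_t(x)−a) ≤ exp(−a²/(2t)).

(iii) For x∼y, we have ‖Pᵗ(x,·)−Pᵗ(y,·)‖_TV ≤ θ_t, where θ_t:=4/√(p(t+1)).

*Proof.* By Lemma 4, P maps 1-Lipschitz functions to 1-Lipschitz functions. Put f_x=d(x,·). Then D_t(x)=Pᵗf_x(x) and |f_x−f_y|≤d(x,y), which gives (i).

Given the past, the martingale P^{t−k}f_x(X_k) takes its next value in an interval of length 2. This gives the variance bound. The Azuma–Hoeffding inequality gives the tail bound.

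For (iii) we may assume t≥1. Iterate Lemma 4 until the meeting time T, and then move the walks together. Let Z_k be their distance, and put λ=√(2/(pt)). We have eᵛ≥1+v for all v, and eᵛ≥1+v+v²/2 for v≥0. Hence, on {T>k},

$$\mathbf E[e^{-\lambda(Z_{k+1}-Z_k)}\mid\mathcal F_k]\ge 1+p\lambda^2/2=1+1/t.$$

So e^{−λZ_k}(1+1/t)^{−(k∧T)} is a submartingale. Since (1+1/t)ᵗ≥2, this gives e^{−λ}≤1−**P**(T>t)/2. Therefore **P**(T>t)≤2λ≤θ_t. ∎

## 3. Diffusivity

For finitely supported g, put

$$\|g\|=\sum_x\pi(x)|g(x)|,\qquad \|\nabla g\|=\tfrac12\sum_{x,y}\pi(x)P(x,y)|g(x)-g(y)|.$$

In the next two lemmas, fix t≥1 and R>0 with R²≥8t, and set

$$h=\frac{\sqrt p\,R}{40\,t}.$$

The first lemma uses Ledoux's semigroup approach to Buser's inequality [7]; see [8] for Ollivier curvature.

**Lemma 6.** If S has diameter at most R/2 and D_t≥R on S, then ‖∇1_S‖≥hπ(S).

*Proof.* We may assume S≠∅, so that R≤t. By Lemma 5(ii), Pᵗ(x,S)≤exp(−R²/(8t)) for x∈S.

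Let τ=⌈8t²/R²⌉. Then τ≤t and τ≤9t²/R². By laziness, P has spectrum in [0,1] on L²(π). Jensen's inequality for the spectral measure of 1_S gives

$$\frac{\langle 1_S,P^\tau1_S\rangle}{\pi(S)}\le\left(\frac{\langle 1_S,P^t1_S\rangle}{\pi(S)}\right)^{\tau/t}\le e^{-1}.$$

By Lemma 5(iii), Pᵏ1_S changes by at most θ_k across an edge. Summation by parts therefore gives

$$(1-e^{-1})\pi(S)\le\sum_{k<\tau}\langle1_S,(I-P)P^k1_S\rangle\le\|\nabla1_S\|\sum_{k<\tau}\theta_k\le\frac{24t}{\sqrt p\,R}\|\nabla1_S\|.$$

Finally, (1−e⁻¹)/24>1/40. ∎

Next we cut an arbitrary set into pieces of small diameter, using the heat kernel at an earlier time. Heat-kernel decompositions were used in this subject in [6, 2].

**Lemma 7.** Suppose θ_s+2/R≤h/4. Let A be a finite set on which D_t≥R and D_s≤R/8. Then π(A^{+1})≥(1+h/4)π(A).

*Proof.* For z∈V define

$$k_z(x)=P^s(x,z)\,\bigl(1-4d(x,z)/R\bigr)_+,\qquad g_z=1_A\,k_z.$$

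For a>0, the set {g_z>a} lies in A and has diameter at most R/2. Applying Lemma 6 and integrating over a gives ‖∇g_z‖≥h‖g_z‖. For x∈A we have Σ_z k_z(x)≥1−4D_s(x)/R≥1/2. Hence

$$\sum_z\|\nabla g_z\|\ge \tfrac h2\,\pi(A).$$

On the other hand, Σ_z k_z≤1 everywhere, and Σ_z|k_z(x)−k_z(y)|≤2θ_s+4/R for x∼y. Thus

$$\sum_z|g_z(x)-g_z(y)|\le|1_A(x)-1_A(y)|+1_A(x)(2\theta_s+4/R).$$

Summing over edges gives

$$\sum_z\|\nabla g_z\|\le\|\nabla1_A\|+(\theta_s+2/R)\,\pi(A).$$

It follows that ‖∇1_A‖≥hπ(A)/4. By reversibility, ‖∇1_A‖=Σ_{y∉A}π(y)P(y,A)≤π(A^{+1}∖A). ∎

**Proof of Theorem 1(a).** We use induction on t, simultaneously for all K≥10⁵/p. For t=0 the set in question is empty. For t≥1 put

$$R=K\sqrt t/2,\qquad s=\lfloor t/4096\rfloor,\qquad a=10^{-5}\sqrt p\,K^2.$$

Then R²≥8t and a≥1. Also

$$\theta_s+\frac2R\le\frac{256}{\sqrt{pt}}+\frac4{K\sqrt t}\le\frac{\sqrt p\,K}{320\sqrt t}=\frac h4.$$

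Let A={x∈Λ : D_t(x)>2R and D_s(x)≤R/16}. We claim that

$$\pi(A)\le e^{-a}\,\pi(\Lambda^{+K\sqrt t}).\tag{2}$$

We may assume A≠∅, so that R≤t and h≤1. By Lemma 5(i), Lemma 7 applies to A^{+j} for every integer 0≤j≤R/32. Since ⌊R/32⌋+1≤K√t,

$$\pi(\Lambda^{+K\sqrt t})\ge(1+h/4)^{R/32}\pi(A)\ge e^{hR/256}\pi(A).$$

As hR/256=√p K²/40960≥a, this proves (2).

If x∈Λ∖A and D_t(x)>K√t, then

$$D_s(x)>K\sqrt t/32\ge 2K\sqrt s.$$

By the induction hypothesis for (s,2K), these vertices have measure at most 2e^{−4a}π(Λ^{+K√t}). Since e^{−a}+2e^{−4a}≤2e^{−a}, the induction is complete. ∎

## 4. Volume doubling

Let Q=(I+P)/2. It satisfies all our assumptions with p/2 in place of p. Write D̃_t for its expected displacement. The next proof is a discrete form of coupling by change of measure [1].

**Lemma 8.** Let r,t≥1 be integers. If D̃_t(x)≤r/4, then

$$\operatorname{vol}(x,2r)\le4\exp\!\big(384r^2/(pt)\big)\operatorname{vol}(x,r).$$

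*Proof.* Every y∈A^{+1} has P(y,A)≥p. So stationarity gives π(A^{+1})≤π(A)/p, and we always have

$$\operatorname{vol}(x,2r)\le p^{-r}\operatorname{vol}(x,r)\le e^{r/p}\operatorname{vol}(x,r).\tag{3}$$

This settles the case t<16r. Otherwise put ε=8r/t≤1/2, and fix y∈B(x,2r).

Define a chain (X_k,Y_k) started at (x,y). On the diagonal, both coordinates make the same Q-step. From (a,b) with a≠b:

- with probability 1/2, use the coupling of Lemma 4;
- with probability ε, keep a and move b to the next vertex b′ of a fixed geodesic towards a;
- otherwise, stay put.

Then X is a Q-chain. The distance Z_k=d(X_k,Y_k) satisfies E Z_{k+1}≤E Z_k−ε**P**(Z_k>0). Since 0 is absorbing, **P**(Z_t>0)≤2r/(εt)=1/4. By Markov's inequality, X_t lies in B:=B(x,r) with probability at least 3/4. Hence **P**(Y_t∈B)≥1/2.

Given the joint past, the law of Y_{k+1} is either Q(b,·) or Q(b,·)+ε(δ_{b′}−δ_b). Its relative entropy with respect to Q(b,·) is bounded by its χ²-divergence, which is at most

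$$\varepsilon^2\left(\frac1{Q(b,b')}+\frac1{Q(b,b)}\right)\le\frac{3\varepsilon^2}p.$$

By convexity, the same bound holds given only the past of Y. By the chain rule, the path of Y up to time t has relative entropy at most 3tε²/p=192r²/(pt) with respect to the Q-chain from y. Data processing for the event {Y_t∈B} gives

$$\tfrac12\log\frac1{Q^t(y,B)}-\log2\le\frac{192r^2}{pt}.$$

Insert this lower bound for Qᵗ(y,B) into π(B)≥Σ_{y∈B(x,2r)}π(y)Qᵗ(y,B). ∎

**Proof of Theorem 1(b).** Define K>0 by u=13000K²/p. For C large enough, K≥2·10⁵/p. Put t=⌊r²/(16K²)⌋.

If t=0, then r<4K, and the exceptional set is empty by (3). Otherwise K√t≤r/4 and t≥r²/(32K²). By Lemma 8, every x with D̃_t(x)≤K√t has doubling ratio at most 4exp(12288K²/p)≤eᵘ. Now apply Theorem 1(a) to Q. ∎

**Proof of Corollary 2 and (1).** Integrate the tail bounds of Theorem 1, using D_t≤t and the variance bound of Lemma 5(ii). For every finite Λ this gives

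$$\sum_{x\in\Lambda}\pi(x)\,\mathbf E_x d(x,X_t)^2\le\frac{Ct}{p^2}\,\pi(\Lambda^{+t}),\qquad \sum_{x\in\Lambda}\pi(x)\log\frac{\operatorname{vol}(x,2r)}{\operatorname{vol}(x,r)}\le\frac C{p^3}\,\pi(\Lambda^{+r}).$$

For finite graphs take Λ=V. An infinite non-negatively curved transitive graph is amenable [2, Corollary 2.2]. Letting Λ run through a Følner sequence gives (1).

It remains to bound Φ=min{‖∇1_S‖/π(S) : 0<π(S)≤1/2}. Integrating over level sets gives ‖g−med(g)‖≤‖∇g‖/Φ, and hence ‖g−π(g)‖≤2‖∇g‖/Φ. Apply this to g=Pᵗ(·,z) and sum over z. It follows that the stationary pair (X₀,X_t) is within total variation distance θ_t/Φ of π⊗π.

For t=⌊256/(pΦ²)⌋ this distance is at most 1/4. Put m=4E_π d(X₀,X_t)≤Cp^{-3/2}/Φ. Two independent samples from π are then within distance m with probability at least 1/2. So vol(x,m)≥1/2 for some x. The 1-Lipschitz function (d(x,·)−m)₊ has median 0, so its mean is at most 1/Φ. Thus ℓ≤2(m+1/Φ). ∎

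## 5. The counterexample

We build a strip that widens slowly, but at an exponential rate over long stretches. The horizontal motion is a birth–death chain with a log-concave measure. The vertical motion has slightly positive curvature, which absorbs the errors caused by widening.

Throughout, η>0 is a sufficiently small absolute constant. Constants implied by O(·) and ≍ are absolute and independent of η.

### 5.1. The strip

Let N≥3 be a large integer and x_k=N^{5·2^k} for k≥0, so that x_{k+1}=x_k². Define M on [x₀,∞) by M(x_k)=x_k^{1/5}, with log M affine on each [x_k,x_{k+1}]. Then log M is increasing and concave. Its slope on [x_k,x_{k+1}] is

$$b_k=\frac{\log x_{k+1}}{10(x_{k+1}-x_k)}.$$

On this interval M′M³≤b_k x_{k+1}^{4/5}. Fix N so large that this is at most η for all k. Put n(x)=⌊M(x)⌋ and

$$W=\{(x,y)\in\mathbb Z^2:\ x\ge x_0,\ 0\le y\le n(x)\}.$$

Join two points of W when their ℓ^∞-distance is 1. For each n≥N, the integers x with n(x)=n form an interval I_n with |I_n|−1≥n³/(2η).

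### 5.2. The columns

Put ρ_y=1+(y+1)⁻² and α=√26/10. Define two vectors of length n:

$$S_n=(\rho_0,\dots,\rho_{n-3},\tfrac12,\tfrac15),\qquad T_n=(\rho_0,\dots,\rho_{n-3},\rho_{n-2},\alpha).$$

As x runs through I_n, let (r₀,…,r_{n−1}) move from S_n to T_n in equal linear steps. Its entries lie in [1/5,2], and they decrease with gaps at least 2n⁻³.

On column x put m_x(0)=1 and m_x(y+1)=r_y²m_x(y). Let ν_x be m_x normalized to a probability measure on {0,…,n}, extended by zero. Since ∏ρ_y<∞, we have m_x(y)≍1 and ν_x(y)≍1/n on the column.

For a kernel K, write up(y)=K(y,y+1) and down(y)=K(y,y−1). Let K_x⁰ be the birth–death kernel on {0,…,n} with

$$\mathrm{up}(y)=\frac{r_y}{10}\quad(y<n),\qquad \mathrm{down}(y)=\frac1{10r_{y-1}}\quad(y>0),\qquad \mathrm{up}(n)=\mathrm{down}(0)=0.$$

It is reversible for ν_x. All its entries with |y−y′|≤1 are at least 1/50. For 0≤y<n,

$$\mathrm{up}(y)-\mathrm{up}(y+1)\ge\frac1{20n^3},\qquad \mathrm{down}(y+1)-\mathrm{down}(y)\ge\frac1{20n^3}.\tag{4}$$

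### 5.3. Transport between columns

Put q_x(y)=ν_x(y)K_x⁰(y,y+1), extended by zero, and F_x(y)=Σ_{j≤y}(ν_x(j)−ν_{x+1}(j)). Define

$$J_x(y,y+1)=q_x(y)+F_x(y),\qquad J_x(y+1,y)=q_x(y),$$

$$J_x(y,y)=\nu_x(y)-q_x(y)-q_x(y-1)-F_x(y),$$

and let all other entries be zero. The row sums of J_x are ν_x and its column sums are ν_{x+1}. Put

$$K_x^{+1}(y,y')=\frac{J_x(y,y')}{\nu_x(y)},\qquad K_{x+1}^{-1}(y',y)=\frac{J_x(y,y')}{\nu_{x+1}(y')}.$$

There are two kinds of step from x to x+1.

**Slow steps: n(x+1)=n(x)=n.** The functions m_x and m_{x+1} differ only at n−1 and n, and only by O(ηn⁻³). Therefore Σ_y|ν_x(y)−ν_{x+1}(y)|=O(ηn⁻⁴). The same bound holds for |F_x|, and F_x(n)=0. It follows that

$$K_x^{+1},\ K_{x+1}^{-1},\ K_{x+1}^0\ \text{ differ entrywise from } K_x^0\text{ by }O(\eta n^{-3}).\tag{5}$$

**Splitting steps: n(x)=n and n(x+1)=n+1.** The vector changes from T_n to S_{n+1}. Since α²=1/4+1/100, the top mass splits into two parts and all other masses are unchanged. So F_x vanishes except at n, where it equals ν_x(n)/26.

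The four kernels in the table below agree in all rows y≤n−2, and they have the same value of down(n−1). Their common values satisfy up(n−2)>1/10 and down(n−1)<1/10. The remaining values are as follows.

| kernel | up(n−1) | up(n) | up(n+1) | down(n) | down(n+1) |
|---|---|---|---|---|---|
| K_x⁰ | α/10 | 0 | – | 1/(10α) | – |
| K_x^{+1} | α/10 | 1/26 | – | 1/(10α) | – |
| K_{x+1}^{−1} | α/10 | 0 | 0 | 2α/5 | 1 |
| K_{x+1}⁰ | 1/20 | 1/50 | 0 | 1/5 | 1/2 |

Thus all four kernels have up(n−1)∈[0.05,0.051], up(n)<0.039 and down(n)∈[0.19,0.21].

For small η, in both kinds of step the K's are Markov kernels. All their entries corresponding to equal or adjacent points of W are at least c.

**Lemma 9.** Let K and K′ be any two of the kernels K_x^s, K_{x+1}^s with s∈{−1,0,1}. Whenever the rows involved exist,

$$\mathrm{up}'(y+1)\le\mathrm{up}(y),\qquad \mathrm{down}'(y+1)\ge\mathrm{down}(y),\qquad \mathrm{up}(y)+\mathrm{down}'(y)\le1.$$

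*Proof.* These kernels involve at most three consecutive steps, of which at most one is splitting. If all are slow, the first two inequalities follow from (4) and (5) for small η.

Suppose one step splits height n into height n+1. By (5), each kernel is within O(ηn⁻³) of a tabulated kernel with the same domain. By (4) and the table, any two tabulated kernels satisfy the first two inequalities with margin at least cn⁻³, with one exception. The exception is up′(n+1)≤up(n), and this holds because up′(n+1) is exactly zero. For small η the margins absorb the errors.

For the third inequality, up≤1/4 always. Also down′≤3/4, except in the new row n+1 at a splitting step, where up=0. ∎

### 5.4. The chain and its curvature

Define horizontal step probabilities by

$$a_x^{+1}=\frac{M(x+1)}{4M(x)},\qquad a_x^{-1}=\tfrac14\,\mathbf 1_{\{x>x_0\}},\qquad a_x^0=1-a_x^{+1}-a_x^{-1}\ge\tfrac14.$$

On W put

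$$P_0\big((x,y),(x+s,y')\big)=a_x^sK_x^s(y,y'),\qquad \pi(x,y)=M(x)\nu_x(y).$$

This chain is reversible. Within a column this follows from the reversibility of K_x⁰. Between (x,y) and (x+1,y′), the flow in either direction is M(x+1)J_x(y,y′)/4. Moreover π≍1, and P₀(v,v′)≍1 whenever v and v′ are equal or adjacent.

**Lemma 10.** P₀ has non-negative sectional curvature.

*Proof.* Given a uniform variable U on (0,1), generate a step in {−1,0,1} by taking −1 if U<down, +1 if U>1−up, and 0 otherwise. Start two walkers at adjacent points (x,y) and (x′,y′), where x′∈{x,x+1}. Use one uniform variable for both horizontal steps s,s′. Use an independent one for both vertical steps ξ,ξ′.

If x′=x, then s′=s. If x′=x+1, then s′≤s, because a^{+1} is non-increasing by log-concavity and a^{−1} is non-decreasing. In both cases the new horizontal coordinates differ by at most 1.

Now condition on s,s′ and apply Lemma 9. If y′=y+1, then ξ′≤ξ, so the new vertical coordinates differ by at most 1. The case y′=y−1 is symmetric. If y′=y, the third inequality of Lemma 9 rules out {ξ,ξ′}={−1,1}. ∎

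To remove the loops, take the vertex set W×{0,1}. Give (v,i) and (v′,j) the conductance π(v)P₀(v,v′)/2 when v∼v′. Give (v,0) and (v,1) the conductance π(v)P₀(v,v).

This is a simple graph with degrees at most 17 and |B(z,r)|≤2(2r+1)². After rescaling, its conductances lie in [c,1]. Its random walk projects to P₀. Two vertices are within distance 1 exactly when their projections are, so Lemma 10 lifts to this graph. It passes to the lazy walk by using a common coin for the laziness.

### 5.5. Proof of Theorem 3

Balls of radius at least 1 are preimages of balls in W. So it suffices to work on W with the kernel (I+P₀)/2. Let o=(x₀,0), so that d(o,(x,y))=max(x−x₀,y). Put R=x_{k+1} and let k→∞. Then

$$b_k\sim\frac{\log R}{10R},\qquad M(\beta R+O(1))=R^{(1+\beta)/10+o(1)}\quad\text{for fixed }\beta\in(0,1).$$

*Volume.* Take r=⌊R/2⌋. The balls B(o,r) and B(o,2r) are unions of full columns, and column x has mass M(x). Counting only the columns in [0.9R,R] for the lower bound, we get

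$$\operatorname{vol}(o,r)\le R^{1.15+o(1)},\qquad \operatorname{vol}(o,2r)\ge R^{1.19+o(1)}.$$

This proves item 1.

*Displacement.* Let H_j≥0 be the horizontal coordinate of the walk from o, minus x₀. It is a submartingale. Before the hitting time τ of column R, its drift is at least (e^{b_k}−1)/8≥b_k/8. For t=⌈8R/b_k⌉ we obtain

$$D_t(o)\ge\mathbf E H_{t\wedge\tau}\ge\max\Big\{(R-x_0)\,\mathbf P(\tau\le t),\ \frac{b_kt}8\,\mathbf P(\tau>t)\Big\}\ge\frac{R-x_0}2.$$

Since t∼80R²/log R, we have t log t∼160R². This proves item 2.

*Harnack inequality.* Put f(x,y)=Σ_{j=x+1}^{R}1/M(j). For x₀<x<R this function is positive. It is harmonic there because a_x^{+1}/M(x+1)=a_x^{−1}/M(x).

Let r=⌊R/10⌋ and z=(5r,0). The ball B(z,2r) lies in this region, and (4r,0)∈B(z,r). Shifting the summation index gives

$$f(4r,0)\ge e^{b_kr}f(5r,0)=R^{1/100+o(1)}f(5r,0).$$

This proves item 3. ∎

## 6. Two consequences

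**The Gaussian tail in Theorem 1(a) is optimal.** In the example take Λ={o} and K=c√(log t), with t as in item 2 and c small. Then o is exceptional, while π(o)/π(Λ^{+K√t})≥t^{−C}=e^{−C′K²}. So K² cannot be replaced by a function of larger order.

**The pointwise conjecture is unstable.** The conjecture in [2] allows multiple edges. Fix ε>0 and take L large. Replace each edge of conductance w in Theorem 3 by ⌈Lw⌉ parallel edges of conductance Lw/⌈Lw⌉. The walk is unchanged, the degrees are bounded in terms of ε, and all conductances lie in [1−ε,1]. So any proof of pointwise diffusivity or doubling for unweighted multigraphs must use the exact equality of the conductances.
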